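# A dichotomy theorem for periodic constraint satisfaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** A periodic constraint satisfaction problem consists of finitely many constraints together with all their translates by $\mathbb Z^d$. We classify these problems for every finite constraint language. For $d\ge2$, satisfiability is decidable exactly when the language has a weak near-unanimity polymorphism. With the dimension part of the input, it is decidable in polynomial time exactly when the language has bounded width. Neither statement needs a complexity assumption. The main step is a fixed point theorem: every nonempty subshift preserved by a weak near-unanimity operation contains a periodic point. The proofs apply periodicity lattices, used by Edelsbrunner and Heiss for connected components of periodic complexes, to classes of logically equivalent statements about a solution.

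## 1. Introduction

### 1.1 The problem

A *language* $\Gamma$ is a finite set of relations on a finite set $A$. A *$d$-dimensional periodic instance* over $\Gamma$ has a finite set $T$ of *tracks*, the variable set $T\times\mathbb Z^d$, and finitely many generating constraints
$$R\big((t_1,a_1),\dots,(t_k,a_k)\big),\qquad R\in\Gamma,\quad t_i\in T,\quad a_i\in\mathbb Z^d .$$
The offsets $a_i$ are written in binary. A *solution* is a map $x:T\times\mathbb Z^d\to A$ such that
$$\big(x(t_1,a_1+g),\dots,x(t_k,a_k+g)\big)\in R$$
for every generating constraint and every $g\in\mathbb Z^d$. A solution is *periodic* if a finite-index subgroup of $\mathbb Z^d$ fixes it.

Let $\mathrm{Per}_d(\Gamma)$ be the problem of deciding whether a solution exists. Let $\mathrm{Per}(\Gamma)$ be the same problem with $d\ge1$ part of the input. For which $\Gamma$ are these problems decidable, and for which are they in P?

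A *polymorphism* of $\Gamma$ is an operation on $A$ that preserves each relation of $\Gamma$ when applied coordinatewise. A *weak near-unanimity operation* (WNU) is an operation of arity at least 3 satisfying
$$w(y,x,\dots,x)=w(x,y,x,\dots,x)=\dots=w(x,\dots,x,y).$$
We do not require idempotence, that is, $w(x,\dots,x)=x$. The language has *bounded width* if it has WNU polymorphisms of all arities $n\ge3$. This is equivalent to its finite instances being solvable by local consistency [2, 23].

### 1.2 Previous results

For finite instances, Bulatov [6] and Zhuk [22] proved that a WNU polymorphism gives a polynomial-time algorithm. All other languages are NP-complete. This does not decide periodic instances, because it gives neither a bound on the size of an unsatisfiable subinstance nor a finite certificate of satisfiability.

The following was known about the periodic problem.

* Berger [4] proved that tiling the plane by Wang tiles is $\Pi^0_1$-complete and that aperiodic tile sets exist.
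* Freedman [11] proposed that polynomial-time problems should remain decidable in suitable infinite limits. He showed that on $\mathbb Z^2$, periodic 2-SAT is decidable and periodic 3-SAT is not [12]. See [5] for other groups.
* Marathe, Hunt, Rosenkrantz and Stearns [18] studied periodic Boolean satisfiability systematically, including a polynomial-time algorithm for Horn formulas.
* Chen [8] studied the problem over arbitrary finite domains and identified two polynomial-time subclasses.
* The MIT–ULB CompGeom Group [1] proved that periodic 2-SAT and Horn-SAT are in P in every dimension, and that periodic 3-SAT and 1-in-3-SAT are $\Pi^0_1$-complete in the plane.
* For the larger class of automatic instances, Cuvelier and Morvan [9] proved that decidability is equivalent to finite duality. This condition is much more restrictive than bounded width.

To my knowledge, neither the decidable nor the polynomial-time languages had been determined for periodic instances.

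### 1.3 New results

**Theorem A.** *Let $G$ be a virtually polycyclic group, for example $\mathbb Z^d$, acting on a set $V$ with finitely many orbits. Let $A$ be finite. If $X\subseteq A^V$ is nonempty, closed, $G$-invariant and preserved by a WNU, then some point of $X$ is fixed by a finite-index subgroup of $G$.*

The set $X$ need not be of finite type.

**Theorem B.** *For every language $\Gamma$ and every $d\ge2$, the following are equivalent.*

1. *$\Gamma$ has a WNU polymorphism.*
2. *Every satisfiable instance of $\mathrm{Per}_d(\Gamma)$ has a periodic solution.*
3. *$\mathrm{Per}_d(\Gamma)$ is decidable.*

*If these hold, $\mathrm{Per}(\Gamma)$ is decidable too. Otherwise $\mathrm{Per}_d(\Gamma)$ is $\Pi^0_1$-complete.*

So the contrast Freedman found between 2-SAT and 3-SAT extends to all finite languages, and the dividing line is that of Bulatov and Zhuk. In particular, the two adjacency relations of any aperiodic Wang tile set form an NP-complete language.

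**Theorem C.** *If $\Gamma$ has bounded width, then $\mathrm{Per}(\Gamma)$ is in P. If $\Gamma$ has a WNU polymorphism but does not have bounded width, then $\mathrm{Per}(\Gamma)$ is EXPSPACE-hard, and there is a prime $p$ such that $\mathrm{Per}_d(\Gamma)$ is $\mathrm{Mod}_p\mathrm P$-hard for every $d\ge2$.*

| Language | Fixed $d\ge2$ | $d$ in the input |
|---|---|---|
| bounded width | P | P |
| WNU, not bounded width | decidable, $\mathrm{Mod}_p\mathrm P$-hard | decidable, EXPSPACE-hard |
| no WNU | $\Pi^0_1$-complete | $\Pi^0_1$-complete |

Since $\mathrm P\ne\mathrm{EXPSPACE}$, the problem $\mathrm{Per}(\Gamma)$ is in P if and only if $\Gamma$ has bounded width. The same holds for each fixed $d\ge2$ unless $\mathrm{NP}=\mathrm{RP}$, by [21].

### 1.4 Method and credit

Edelsbrunner and Heiss [10] describe the components of an infinite periodic graph, which they call *shadows*, through the finite quotient graph. Each quotient component carries a *periodicity lattice*, the stabilizer of its shadows, which is computed from the drift vectors of its loops. Passing to a sublattice *splinters* a quotient component into several. As they note, periodicity lattices appeared earlier, for example in work of Cohen and Megiddo.

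We apply this description to the graph whose vertices are the statements "$x_v\in C$" and whose edges are logical equivalences. The quotient may confuse two different shadows that concern the same variable. In Lemma 3 we splinter such shadows apart, which lets us shrink infinitely many domains at once, consistently and periodically. In Section 4, the drift computation detects contradictions in polynomial time.

The strategy of shrinking domains to strong subuniverses is Zhuk's [23]. The fact that probability increases along implications was used by Barto and Kozik [3]. Lemma 4 is a duality argument of the kind used for group shifts by Kitchens and Schmidt [15].

## 2. Algebraic tools

A *subuniverse* of an algebra is a subset closed under its operations. It is *nontrivial* if it is nonempty and proper. A relation is *subdirect* if it projects onto each factor. A *section* is a quotient of a subalgebra, where we require the quotient to have at least two elements.

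A *projection algebra* has only projections as operations. An idempotent algebra is *$p$-affine* if its universe can be identified with $\mathbb F_p^s$, $s\ge1$, so that $x-y+z$ is a term operation and the relation $x_1+x_2=x_3+x_4$ is invariant.

A subuniverse $B$ of $\mathbf D$ is *binary absorbing* if some binary term operation $f$ satisfies $f(B,D)\cup f(D,B)\subseteq B$. Zhuk [23, §3] also defines *central* and *PC* subuniverses. We need only the following properties, valid for every finite idempotent algebra $\mathbf D$. Numbering follows the arXiv version of [23].

**(Z1)** If $|D|\ge2$ and $\mathbf D$ has a WNU term operation, then $\mathbf D$ has a nontrivial binary absorbing, central or PC subuniverse, or a $p$-affine quotient. (Theorem 3.3 and Lemma 3.4. The remaining alternative there is a projection section, which a WNU excludes.)

**(Z2)** Let $R$ be a subdirect subuniverse of $\mathbf D^2$, and let $C'=\{b:(a,b)\in R\text{ for some }a\in C\}$. If $C$ is central, so is $C'$. If $C$ is PC and $\mathbf D$ has no nontrivial central subuniverse, then $C'$ is PC. Here $C'=D$ is allowed. (Theorem 3.5(2).)

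**(Z3)** Let $R$ be a subdirect subuniverse of $\mathbf D^n$ with $n\ge3$. Let $C_1,\dots,C_n$ be all central or all PC. If every $n-1$ of the conditions $x_i\in C_i$ are met by some $x\in R$, then all $n$ are. (Theorem 3.5(3).)

**(Z4)** If $\mathbf D$ has no WNU term operation of a given arity $n\ge3$, then it has a projection section, or a $p$-affine section with $p\mid n$. (Lemma 4.5.)

The next lemma is standard.

**Lemma 1.** *Let $w$ be a WNU on a finite set $A$, and put $u(a)=w(a,\dots,a)$. Choose $k\ge1$ with $u^{2k}=u^k$. Then $w'=u^{2k-1}\circ w$ restricts to an idempotent WNU on $u^k(A)$. Every set of tuples preserved by $w$ is preserved by $u^k$ and by $w'$.*

*Proof.* The operation $w'$ satisfies the WNU identities and takes values in $u^k(A)$. For $a\in u^k(A)$ we have $w'(a,\dots,a)=u^{2k}(a)=a$. Both $u^k$ and $w'$ are term operations of $(A;w)$. ∎

In Theorems B and C we may assume that $\Gamma$ is a *core*, meaning that all its unary polymorphisms are bijections. Indeed, take a unary polymorphism $e$ with smallest image, replace it by a power so that $e\circ e=e$, and restrict all relations to $e(A)$. The result is a core. Composing with $e$ shows that this changes neither satisfiability, nor periodic satisfiability, nor the arities of WNU polymorphisms.

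For a core $\Gamma$, let $\mathbf A$ be the algebra of all its idempotent polymorphisms. By Lemma 1, $\Gamma$ has a WNU of arity $n$ if and only if $\mathbf A$ does.

## 3. Periodic points

The action on $A^V$ is $(gx)_{gv}=x_v$. Every finite-index subgroup $H$ of $G$ is virtually polycyclic and has finitely many orbits on $V$. We use three classical properties of such a group $H$.

**(G1)** $H$ is amenable. So every continuous action on a nonempty compact metrizable space has an invariant probability measure.

**(G2)** If $\Lambda\le H$ and $h\in H\setminus\Lambda$, then $h\notin N\Lambda$ for some finite-index normal subgroup $N$ of $H$ (Mal'cev [17]).

**(G3)** In a finitely generated $\mathbb F_p[H]$-module, every nonzero element lies outside some submodule of finite index (Jategaonkar [13], Roseblade [20]).

For $\mathbb Z^d$, (G2) follows from the structure of finitely generated abelian groups, and (G3) from Krull's intersection theorem and the Nullstellensatz.

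### 3.1 Three lemmas

**Lemma 2.** *Let $Y\subseteq A^V$ be nonempty, closed, $H$-invariant and preserved by an idempotent operation $w$. Then $Y$ carries an $H$-invariant probability measure whose support is preserved by $w$.*

*Proof.* Let $n$ be the arity of $w$. Take an invariant measure $\mu_0$ by (G1). Let $\mu_{i+1}$ be the image of $\mu_i^{\otimes n}$ under the continuous equivariant map $w:Y^n\to Y$. Each $\mu_i$ is invariant.

The supports satisfy $S_{i+1}=w(S_i,\dots,S_i)\supseteq S_i$, where the inclusion uses idempotence. The measure $\sum_{i\ge0}2^{-i-1}\mu_i$ has support $\overline{\bigcup_i S_i}$. The increasing union is preserved by $w$, and by continuity so is its closure. ∎

For $Y\subseteq A^V$, $v\in V$ and $C\subseteq A$, define the *event*
$$[v,C]=\{x\in Y:x_v\in C\}.$$
It is a clopen subset of $Y$. Different pairs $(v,C)$ may define the same event. The pairs defining one event $E$ play the role of a shadow, and the stabilizer $\Lambda_E$ of $E$ is its periodicity lattice.

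**Lemma 3 (periodic choice).** *Let $Y\subseteq A^V$ be the support of an $H$-invariant probability measure $\mu$. Let $U\subseteq V$ be $H$-invariant, with $\mathrm{pr}_vY=D$ for all $v\in U$. Let $\mathcal S$ be a nonempty family of nonempty subsets of $D$ such that*
$$\mathrm{pr}_v[u,C]\in\mathcal S\cup\{D\}\qquad\text{for all }u,v\in U\text{ and }C\in\mathcal S. \tag{1}$$
*Then there are a finite-index subgroup $N\le H$ and an $N$-invariant choice of sets $C_v\in\mathcal S$, $v\in U$, such that the events $[v,C_v]$ intersect pairwise.*

*Proof.* Let $\mathcal E$ be the set of events $[v,C]$ with $v\in U$ and $C\in\mathcal S$. Since $h[v,C]=[hv,C]$, the group $H$ acts on $\mathcal E$ with finitely many orbits. At a fixed $v$, different sets $C$ give different events, because $\mathrm{pr}_vY=D$.

*Step 1: splintering.* We find a finite-index normal subgroup $N$ such that different events at the same variable lie in different $N$-orbits.

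Fix representatives of the finitely many $H$-orbits in $U$. Consider distinct events $E,E'$ at one representative. If they lie in different $H$-orbits, there is nothing to do. Otherwise fix $h$ with $E'=hE$. Then $h\notin\Lambda_E$, so (G2) gives a finite-index normal subgroup $N'$ with $h\notin N'\Lambda_E$. No $n\in N'$ satisfies $nE=E'$, since this would give $h\in n\Lambda_E$.

Let $N$ be the intersection of these finitely many subgroups $N'$. It has the required property at the representatives, and by normality at every $v\in U$.

*Step 2: choosing.* The group $N$ has finitely many orbits on $\mathcal E$, and $\mu$ is constant on each. Number the orbits in order of nonincreasing measure, breaking ties arbitrarily. Let $\rho(E)$ be the number of the orbit of $E$. By Step 1, $\rho$ is injective on the events at any one variable.

Let $C_v$ be the unique $C\in\mathcal S$ minimizing $\rho([v,C])$, and put $E_v=[v,C_v]$. This choice is $N$-invariant.

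*Step 3: compatibility.* Take $u,v\in U$, named so that $\rho(E_u)\le\rho(E_v)$. Put $C'=\mathrm{pr}_vE_u$. If $C'=D$, then $E_u$ meets $E_v$.

Otherwise $C'\in\mathcal S$ by (1). The event $E'=[v,C']$ contains $E_u$. By the choice of $C_v$,
$$\rho(E_u)\le\rho(E_v)\le\rho(E').$$
Hence $\mu(E')\le\mu(E_u)$. So $E'\setminus E_u$ is an open subset of $Y$ of measure zero, and it is empty because $\mu$ has full support. Thus $E'=E_u$, and the three values of $\rho$ coincide. Since $E_v$ and $E'$ are both events at $v$, injectivity gives $E_v=E'=E_u$. This set is nonempty. ∎

**Lemma 4.** *Let $H$ act on $W$ with finitely many orbits. Let $Z\subseteq\mathbb F_p^W$ be nonempty, closed, $H$-invariant and preserved by $x-y+z$. Then some point of $Z$ is fixed by a finite-index subgroup of $H$.*

*Proof.* Let $M$ be the space of functions $Z\to\mathbb F_p$ spanned by the constant $\mathbf 1$ and the coordinate functions $\xi_i$, $i\in W$. It is a finitely generated $\mathbb F_p[H]$-module, and $\mathbf 1\ne0$.

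By (G3) there is a finite-index submodule $M'$ with $\mathbf 1\notin M'$. Choose a linear map $\ell:M\to\mathbb F_p$ with $\ell(M')=0$ and $\ell(\mathbf 1)=1$. Put $z_i=\ell(\xi_i)$. The kernel of the action of $H$ on the finite set $M/M'$ has finite index and fixes $z$.

By linearity, $z$ satisfies every affine equation in finitely many coordinates that holds on $Z$. Each finite projection of $Z$ is an affine subspace, so it contains the corresponding projection of $z$. Since $Z$ is closed, $z\in Z$. ∎

### 3.2 Proof of Theorem A

By Lemma 1 we may replace $A$ by $u^k(A)$ and $X$ by the nonempty set $X\cap u^k(A)^V$. So assume that the WNU $w$ is idempotent.

Call $Y\subseteq X$ *admissible* if it is nonempty, closed, preserved by $w$, and invariant under some finite-index subgroup of $G$. The set $X$ is admissible.

Order the subsets of $A$ linearly so that smaller sets come first. Let $D(Y)$ be the last of the sets $\mathrm{pr}_vY$, $v\in V$, in this order. Choose an admissible $Y$ for which $D=D(Y)$ is as early as possible. Let $H$ be a finite-index subgroup preserving $Y$.

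Passing to an admissible subset cannot make $D(Y)$ later, so by minimality it leaves $D(Y)$ unchanged. By Lemma 2 we may therefore assume that $Y$ is the support of an $H$-invariant probability measure.

If $|D|=1$, then $Y$ is a single point, fixed by $H$, and we are done. Suppose $|D|\ge2$. Let $\mathbf D=(D;w)$, and let $U$ be the $H$-invariant set $\{v:\mathrm{pr}_vY=D\}$.

We will find proper subuniverses $C_v$ of $\mathbf D$ for $v\in U$, chosen invariantly under a finite-index subgroup of $H$, such that
$$Y'=\bigcap_{v\in U}[v,C_v]\ne\emptyset. \tag{2}$$
Then $Y'$ is admissible, and every $\mathrm{pr}_vY'$ comes strictly before $D$. This contradicts the choice of $Y$. By (Z1) there are three cases.

*Case 1: $\mathbf D$ has a nontrivial binary absorbing subuniverse $B$.* Let $f$ be the absorbing term, and put $C_v=B$ for all $v\in U$. Suppose $x\in Y$ has values in $B$ on a finite set $F\subseteq U$, and let $v\in U$. Choose $y\in Y$ with $y_v\in B$. Then $f(x,y)\in Y$ has values in $B$ on $F\cup\{v\}$. Induction and compactness give (2).

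*Case 2: $\mathbf D$ has a nontrivial central or PC subuniverse.* Let $\mathcal S$ be the family of nontrivial central subuniverses if there are any, and the family of nontrivial PC subuniverses otherwise. For $u,v\in U$, the relation $\{(x_u,x_v):x\in Y\}$ is a subdirect subuniverse of $\mathbf D^2$. So (Z2) gives (1). Take the sets $C_v$ from Lemma 3.

If (2) fails, compactness gives a minimal finite $F\subseteq U$ with $\bigcap_{v\in F}[v,C_v]=\emptyset$. The events intersect pairwise, so $|F|\ge3$. This contradicts (Z3) for $R=\mathrm{pr}_FY$.

*Case 3: $\mathbf D$ has a $p$-affine quotient.* Let $\varphi:D\to\mathbb F_p^s$ be the quotient map. The set
$$Z=\{(\varphi(x_v))_{v\in U}:x\in Y\}\subseteq\mathbb F_p^{U\times\{1,\dots,s\}}$$
is nonempty, compact and $H$-invariant. It is preserved by $x-y+z$, since this operation is induced by a term in $w$. Take $z\in Z$ from Lemma 4, and put $C_v=\varphi^{-1}(z_v)$. By idempotence, these proper subsets are subuniverses. The choice is invariant under the stabilizer of $z$, and (2) holds because $z\in Z$. ∎

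## 4. The polynomial-time algorithm

Let $\Gamma$ be a core of bounded width. We prove the first statement of Theorem C.

### 4.1 Weak Prague instances

Consider a simple graph with a nonempty set $P_v$ at each vertex and a subdirect relation $P_{uv}=P_{vu}^{-1}\subseteq P_u\times P_v$ on each edge. For a walk $\pi$, let $P_\pi$ be the composition of the relations along $\pi$. Write $B+\pi$ for the image of a set $B$ under $P_\pi$, and $B-\pi$ for its image under $P_\pi^{-1}$.

These data form a *weak Prague instance* if the following hold for every vertex $v$, every $B\subseteq P_v$, and all closed walks $\pi,\pi'$ at $v$.

* **(W1)** If $B+\pi=B$, then $B-\pi=B$.
* **(W2)** If $B+\pi+\pi'=B$, then $B+\pi=B$.

**Theorem (Barto and Kozik [2]; see also [3, §5]).** *Let $\mathbf D$ be a finite idempotent algebra with WNU term operations of all arities $n\ge3$. Every finite weak Prague instance whose sets and relations are subuniverses of $\mathbf D$ and $\mathbf D^2$ has a solution.*

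### 4.2 Preprocessing

We make the constraints binary. Discard unused tracks, and put $P_t=A$ for each remaining track $t$. For each generating constraint $c$ with relation $R$, add a track $c$ with $P_c=R$.

For each distinct variable $(t,a)$ occurring in $c$, add an arc $e$ from $c$ to $t$ with *shift* $a$ and relation
$$P_e=\{(r,b): r\in R,\text{ and } r_i=b\text{ at every position }i\text{ where }(t,a)\text{ occurs}\}.$$

Call this finite graph $Q$. Its periodic lift has an edge from $(c,g)$ to $(t,g+a)$, carrying $P_e$, for each such arc and each $g\in\mathbb Z^d$. The lift is a simple graph. It defines a binary instance that is satisfiable exactly when the input is.

Let $k$ be the largest arity in $\Gamma$, and let $\mathbf D=\mathbf A^k$. Pad elements and shorter tuples by repeating their last entry. Then all $P_t$ and $P_e$ are subuniverses of $\mathbf D$ and $\mathbf D^2$. The size of $D$ depends only on $\Gamma$.

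Walks may traverse arcs in either direction. The *drift* of a walk is the signed sum of its shifts. A closed walk in $Q$ lifts to a closed walk exactly when its drift is zero.

### 4.3 The algorithm

**Step 1.** Consider the linear program asking for probability distributions $\lambda_t$ on $P_t$ and $\lambda_e$ on $P_e$, such that $\lambda_e$ has marginals $\lambda_s,\lambda_t$ for every arc $e$ from $s$ to $t$. If it is infeasible, reject. Otherwise find a solution of largest support, by maximizing each coordinate separately and averaging. Replace all $P_t$ and $P_e$ by the supports of this solution.

**Step 2.** Build a graph $K$ with vertices $(t,C)$, where $C\subseteq P_t$. For each arc $e$ from $s$ to $t$, add an arc with the same shift from $(s,C)$ to $(t,C')$ whenever
$$b\in C\iff b'\in C'\qquad\text{for all }(b,b')\in P_e. \tag{3}$$
A *conflict* is a walk in $K$ of drift zero from some $(t,C)$ to $(t,C')$ with $C\ne C'$. If there is none, accept. Otherwise let $\pi$ be the closed walk in $Q$ underlying one conflict. Replace $P_t$ by $\{b:(b,b)\in P_\pi\}$ and return to Step 1.

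### 4.4 Running time

Along a conflict, (3) shows that every $(b,b')\in P_\pi$ satisfies $b\in C\iff b'\in C'$. So Step 2 removes the nonempty set $C\triangle C'$ from $P_t$. The number of rounds is therefore linear in the number of vertices of $Q$. Step 1 takes polynomial time, and $K$ has size linear in that of $Q$.

A conflict says that two vertices of the periodic lift of $K$ lie in the same shadow. We test this as in [10]. In each component of $K$, choose a root and a spanning tree. Let $\delta(\nu)$ be the drift of the tree path from the root to a vertex $\nu$. Let $\omega_1,\dots,\omega_m$ be the fundamental loops based at the root. Their drifts generate the periodicity lattice $\Lambda$ of the component.

The drifts of the walks from $\nu$ to $\nu'$ form the coset $\delta(\nu')-\delta(\nu)+\Lambda$. So a walk of drift zero exists exactly when
$$\sum_i n_i\,\mathrm{drift}(\omega_i)=\delta(\nu)-\delta(\nu')$$
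has an integer solution. Such a system can be solved in polynomial time, with $d$ part of the input [14].

A solution describes a walk: go from $\nu$ to the root, follow $\omega_1^{n_1}\cdots\omega_m^{n_m}$, and go to $\nu'$. This walk may be exponentially long, but repeated squaring computes its relation $P_\pi$ in polynomial time.

### 4.5 Correctness

*Satisfiable instances are accepted.* By (G1), the solution set of the binary instance carries a translation-invariant probability measure $\mu$. We claim that, throughout the run, $\mu$-almost every solution respects all current sets $P_t$ and $P_e$ at all positions.

This holds initially. If it holds before Step 1, the marginals of $\mu$ form a feasible solution of the linear program. So the algorithm does not reject, and the values it removes have probability zero. There are countably many positions, so the claim persists. In Step 2, the walk $\pi$ lifts to a closed walk at each $(t,g)$. Hence $(x(t,g),x(t,g))\in P_\pi$ almost surely, and the claim persists again.

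*Accepted instances are satisfiable.* First, all sets and relations remain subuniverses. In Step 2, this holds because compositions, intersections and projections of invariant relations are invariant. For Step 1, let $f$ be an $m$-ary operation of $\mathbf D$. The images of the product distributions $\lambda_t^{\otimes m}$ and $\lambda_e^{\otimes m}$ under $f$ form another feasible solution. So the largest supports are preserved by $f$.

At acceptance, each $P_t$ is nonempty and each $P_e$ is subdirect, since they are the supports of $\lambda$. Consider a step along $e$ from $s$ to $t$, in either direction. For $B\subseteq P_s$ and $B'=B+e$,
$$\lambda_s(B)=\lambda_e(B\times B')\le\lambda_e(P_s\times B')=\lambda_t(B').$$
Since $\lambda_e$ has full support, equality holds exactly when $B,B'$ satisfy (3). In that case subdirectness also gives $B'-e=B$.

Suppose a closed walk in the lift carries $B$ back to $B$. Then equality holds at every step, so the successive images of $B$ form a walk in $K$. Reversing its steps proves (W1).

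For (W2), apply this observation to the concatenation of $\pi$ and $\pi'$, based on a track $t$. The first part gives a walk in $K$ from $(t,B)$ to $(t,B+\pi)$. Its drift is zero because $\pi$ is closed in the lift. There are no conflicts, so $B+\pi=B$.

Thus every finite subgraph of the lift is a weak Prague instance. Each has a solution by the Barto–Kozik theorem, and compactness gives a solution of the whole instance. ∎

## 5. Lower bounds and the classification

Let $\Gamma$ be a core, and let $\mathbf A$ be its algebra of idempotent polymorphisms.

### 5.1 Simulation

For a relation $R_0$ on a set $B$, an *$R_0$-system* is a periodic instance over $\{R_0\}$ in which elements of $B$ may also appear as arguments. The next lemma adapts the standard reductions of [7]. It avoids equality constraints and global variables, since a periodic instance over $\Gamma$ need not have either.

**Lemma 5.** *Let $\mathbf B$ be a section of $\mathbf A$. Let $R_0$ be a subuniverse of $\mathbf B^k$, $k\ge2$, whose projection to any two coordinates is $B^2$. Then $R_0$-systems reduce in polynomial time to periodic instances over $\Gamma$ of the same dimension. The reduction preserves both the existence and the nonexistence of solutions, and likewise of periodic solutions.*

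*Proof.* Let $\varphi:S\to B$ be the quotient map from a subalgebra of $\mathbf A$, and put $R=\varphi^{-1}(R_0)$. Replace $R_0$ by $R$, and each constant by a preimage. Applying $\varphi$, or a right inverse of $\varphi$, shows that the two systems are equivalent.

*Removing $R$.* List $R=\{r^1,\dots,r^m\}$ and put $c_i=(r^1_i,\dots,r^m_i)\in A^m$. By the assumption on $R_0$, the tuples $c_1,\dots,c_k$ are distinct and nonconstant.

Take variables $y_c$ for $c\in A^m$, with the finitely many $\Gamma$-constraints saying that $c\mapsto y_c$ is a polymorphism. Substitute the constant $a$ for $y_{(a,\dots,a)}$. The solutions of this gadget are the $m$-ary operations of $\mathbf A$. The possible values of $(y_{c_1},\dots,y_{c_k})$ lie in $R$, because $R$ is invariant, and the projections realize all of $R$.

Replace each generating constraint by a copy of the gadget. Substitute its arguments for the $y_{c_i}$, and use fresh tracks for the remaining gadget variables. Fixing one extension for each tuple of $R$ extends periodic solutions periodically.

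*Removing constants.* Add a track $\kappa_a$ for each $a\in A$, and replace the constant $a$ by the variable $(\kappa_a,0)$. For each relation $R'\in\Gamma$, each $(a_1,\dots,a_l)\in R'$, each unit vector $e_j$, and all $\varepsilon_1,\dots,\varepsilon_l\in\{0,e_j\}$, add the constraint
$$R'\big((\kappa_{a_1},\varepsilon_1),\dots,(\kappa_{a_l},\varepsilon_l)\big).$$
An old solution extends by setting $x(\kappa_a,g)=a$.

Conversely, let $x$ solve the new instance, and put $\alpha_g(a)=x(\kappa_a,g)$. Any map that agrees at each point with $\alpha_g$ or with $\alpha_{g+e_j}$ is a unary polymorphism, hence a bijection. If $\alpha_g(a)\ne\alpha_{g+e_j}(a)$, changing $\alpha_g$ only at $a$ would give two bijections differing at exactly one point. This is impossible, so all $\alpha_g$ equal one bijection $\alpha$.

The inverse of $\alpha$ is a power of $\alpha$, hence a polymorphism. So $\alpha^{-1}\circ x$ solves the instance with constants. It is periodic if $x$ is. ∎

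Padding offsets with zeros turns a two-dimensional instance into a $d$-dimensional one consisting of independent copies. This changes neither satisfiability nor periodic satisfiability. So for fixed dimension it suffices to prove the negative results for $d=2$.

### 5.2 Proof of Theorem B

The solution set of a periodic instance is closed, translation-invariant and preserved by all polymorphisms. So Theorem A gives (1) ⇒ (2), in every dimension.

By compactness, an unsatisfiable instance has a finite unsatisfiable set of constraints. Hence $\mathrm{Per}(\Gamma)$ is in $\Pi^0_1$. Under (2), search in parallel for such a finite set and for a solution of period $1,2,3,\dots$ in all coordinate directions. One search terminates. This proves (2) ⇒ (3), and shows that (1) makes $\mathrm{Per}(\Gamma)$ decidable.

Now suppose (1) fails. Apply (Z4) with a prime $n>\max(|A|,2)$. An $n$-affine section would have more than $|A|$ elements, so $\mathbf A$ has a projection section. Every subset of it is a subuniverse, so we may take its universe to be $\{0,1\}$. Lemma 5 then applies to
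$$\mathrm{NAE}=\{0,1\}^3\setminus\{000,111\}.$$

Given Wang tiles, use one Boolean track per tile. Write clauses saying that each cell holds exactly one tile and that adjacent tiles match. Using auxiliary tracks, rewrite them as clauses of length three. Negation is expressed by $\mathrm{NAE}(y,y,y')$, and
$$a\vee b\vee c\iff\exists y\;\big(\mathrm{NAE}(a,b,y)\wedge\mathrm{NAE}(\neg y,c,0)\big).$$

The resulting NAE-system is satisfiable exactly when the tiles tile the plane, and a periodic solution gives a periodic tiling. By Berger's results [4] and Lemma 5, $\mathrm{Per}_2(\Gamma)$ is $\Pi^0_1$-hard and has a satisfiable instance with no periodic solution. So (2) and (3) fail. ∎

### 5.3 Proof of the lower bounds in Theorem C

Suppose $\Gamma$ has a WNU but does not have bounded width. The WNU excludes projection sections, so (Z4) gives a $p$-affine section $\mathbb F_p^s$. Lemma 5 applies to the relation $z_1+z_2=z_3+z_4$.

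Embed $\mathbb F_p$ as the first coordinate of $\mathbb F_p^s$. A system with constants from $\mathbb F_p$ is solvable over $\mathbb F_p^s$ exactly when it is solvable over $\mathbb F_p$. So it suffices to prove hardness for such systems over $\mathbb F_p$.

For $x:\mathbb Z^d\to\mathbb F_p$, define commuting difference operators by $(\Delta_jx)(g)=x(g+e_j)-x(g)$. In characteristic $p$,
$$(\Delta_j^{p^k}x)(g)=x(g+p^ke_j)-x(g).$$
So $x'=\Delta_j^{p^k}x$ is a single generating constraint. Expanding exponents in base $p$, we can express
$$x'=\Delta^\alpha x,\qquad \Delta^\alpha=\prod_j\Delta_j^{\alpha_j},$$
with auxiliary tracks, in size polynomial in the binary length of $\alpha\in\mathbb N^d$. Sums of tracks, and equality to a track or a constant, are also expressible.

For $\alpha\in\mathbb N^d$ and $g\in\mathbb Z^d$, put $b_\alpha(g)=\prod_j\binom{g_j}{\alpha_j}\bmod p$. Then $b_0$ is the constant $1$, and Pascal's rule gives
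$$\Delta^\beta b_\alpha=\begin{cases}b_{\alpha-\beta}&\text{if }\beta\le\alpha\text{ coordinatewise},\\0&\text{otherwise.}\end{cases} \tag{4}$$

**Dimension two.** Let $m_1,\dots,m_k$ be positive integers in binary with sum $M$, and let $0\le\tau\le M$. Write $c_j$ for the number of sets $I\subseteq\{1,\dots,k\}$ with $\sum_{i\in I}m_i=j$. Deciding whether $c_\tau\not\equiv0\pmod p$ is $\mathrm{Mod}_p\mathrm P$-hard, by the standard parsimonious reduction from SAT to Subset Sum.

Consider the system
$$\Delta_1^{\tau+1}x=0,\qquad \Delta_2^{M-\tau+1}x=0,\qquad \prod_{i=1}^k\big(\Delta_1^{m_i}+\Delta_2^{m_i}\big)\,x=1 .$$
Applying the factors one at a time gives an encoding of polynomial size.

The product equals $\sum_jc_j\Delta_1^j\Delta_2^{M-j}$. The first two equations annihilate every term with $j\ne\tau$, so the third becomes
$$c_\tau\,\Delta_1^\tau\Delta_2^{M-\tau}x=1 .$$
If $p\mid c_\tau$, there is no solution. Otherwise $x=c_\tau^{-1}b_{(\tau,M-\tau)}$ is a solution by (4). This proves $\mathrm{Mod}_p\mathrm P$-hardness.

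**Unbounded dimension.** Given finitely many pairs $u_i,v_i\in\mathbb N^d$, let $\equiv$ be the equivalence relation generated by $u_i+\gamma\equiv v_i+\gamma$ for $\gamma\in\mathbb N^d$. The *boundedness problem for commutative semigroups* asks whether the class $[\alpha]$ of a given $\alpha\in\mathbb N^d$ is finite. Koppenhagen and Mayr [16], building on Mayr and Meyer [19], proved that it is EXPSPACE-complete.

We claim that $[\alpha]$ is finite exactly when the following system is solvable:
$$\Delta^{u_i}x=\Delta^{v_i}x\quad\text{for all }i,\qquad\qquad \Delta^\alpha x=1. \tag{5}$$

Suppose $[\alpha]$ is finite, and put $x=\sum_{\beta\in[\alpha]}b_\beta$. By (4), for every $u\in\mathbb N^d$,
$$\Delta^ux=\sum_{\gamma\in\mathbb N^d:\ u+\gamma\in[\alpha]}b_\gamma .$$
The sums for $u_i$ and $v_i$ are identical. For $u=\alpha$, only $\gamma=0$ occurs, since otherwise the class would contain all the vectors $\alpha+n\gamma$, $n\in\mathbb N$. So $x$ solves (5).

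Suppose instead that $[\alpha]$ is infinite. By Dickson's lemma it contains vectors $\beta$ and $\beta+\gamma$ with $\gamma\in\mathbb N^d\setminus\{0\}$. For a solution $x$ of (5), the function $\Delta^ux$ depends only on the class of $u$. Hence
$$1=\Delta^{\beta+\gamma}x=\Delta^\gamma(\Delta^\beta x)=\Delta^\gamma1=0,$$
a contradiction. This proves the claim and completes the proof of Theorem C. ∎

## 6. What remains open

For languages with a WNU but without bounded width, we prove decidability with no explicit time bound. Our lower bounds for these languages use either binary offsets or unbounded dimension. We do not determine whether all of them admit polynomial-time algorithms when $d$ is fixed and the offsets are written in unary. Theorem B does not depend on the encoding.
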